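\documentclass{amsart}
\usepackage{amssymb,mathrsfs,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\O}{\mathbb{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bk}{\Bbbk}
\newcommand{\ubk}{\underline{\bk}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Ind}{\mathbf{I}}
\newcommand{\Res}{{}'\mathbf{R}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
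\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lead}{Lead}

\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[$\ell$-sections and cuspidal pairs]{The modular generalized Springer correspondence:\\ $\ell$-sections and cuspidal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the modular generalized Springer correspondence of Achar, Henderson, Juteau and Riche, for every connected reductive group and every prime $\ell$, by a uniform rule whose geometric input lies in characteristic zero. The rule comes from a theorem matching modular induction series with the $\ell$-parts of elements of Lusztig's relative Weyl groups. The same theorem lets us finish the classification of cuspidal pairs, which was open at bad primes in types $F_4$, $E_6$, $E_7$ and $E_8$. We prove the conjecture that cuspidal pairs on one orbit have distinct central characters, show that Fourier transform fixes every cuspidal pair, and give a closed formula for the correspondence for $\Sp(2n)$ when $\ell$ is odd.
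\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Summary}

The main theorem of~\cite{AHJR3} asserts that a connected reductive group has a generalized Springer correspondence with coefficients in any big enough field of characteristic $\ell$. It is an existence theorem. It does not say what the bijection is, and in several exceptional cases even the cuspidal pairs that index one of its sides are only counted. This paper strengthens it by identifying both the indexing set and the bijection, in all types and for all $\ell$. We also remove the hypothesis on the field.

\subsection{Formulation of the main result}

Let $G$ be a connected reductive group over $\C$, with Lie algebra $\fg$ and nilpotent cone $\cN_G$. For a field $\E$, let $\fN_{G,\E}$ be the set of pairs $(\cO,\cE)$ labelling the simple objects $\IC(\cO,\cE)$ of $\Perv_G(\cN_G,\E)$. For a Levi subgroup $L$, put $\Gamma_L=N_G(L)/L$ and let $\fz_L$ be the centre of its Lie algebra. A \emph{cuspidal datum} is a triple $c=(L,\cO_L,\cE_L)$ in which $(\cO_L,\cE_L)\in\fN_{L,\E}$ is cuspidal, meaning that all proper parabolic restrictions kill $\IC(\cO_L,\cE_L)$. We write $\Ind^G(c)$ for the parabolic induction of $\IC(\cO_L,\cE_L)$ to $G$, and $\fM_{G,\E}$ for a set of representatives of the conjugacy classes of cuspidal data.

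Fix a prime $\ell$ and a finite extension $\K$ of $\mathbb{Q}_\ell$, with ring of integers $\O$ and residue field $\bk$. We assume that $\K$ contains the $|H|$-th roots of unity whenever $H$ is a group $\Gamma_L$ or a component group $A_L(x)$ with $x\in\cN_L$. By~\cite{Lu1} for $\E=\K$, and by~\cite[Theorem 1.1]{AHJR3} for $\E=\bk$, there is a canonical bijection
\begin{equation}\label{eqn:gsc}
\bigsqcup_{c=(L,\cO_L,\cE_L)\in\fM_{G,\E}}\Irr(\E[\Gamma_L])\ \xrightarrow{\ \sim\ }\ \fN_{G,\E},\qquad (c,F)\mapsto\Psi_c(F).
\end{equation}
The image of $\Psi_c$, called the \emph{induction series} of $c$, consists of the simple quotients of $\Ind^G(c)$. Our choice of $\bk$ is harmless, because \eqref{eqn:gsc} is the same for all big enough fields of characteristic $\ell$~\cite[Lemma 3.3]{AHJR3}.

Let $K_\E$ be the Grothendieck group of $\Perv_G(\cN_G,\E)$ tensored with $\K$, and let $d:K_\K\to K_\bk$ be modular reduction. For $F\in\Irr(\E[\Gamma_L])$, let $\varphi_F$ be its ordinary or Brauer character and $P_F$ its projective cover. Let $\cI_c(P_F)$ be the indecomposable summand of $\Ind^G(c)$ with head $\IC(\Psi_c(F))$. For $w\in\Gamma_L$, assumed $\ell$-regular if $\E=\bk$, set
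\begin{equation}\label{eqn:Q}
Q_{c,w}=\sum_{F}\varphi_F(w^{-1})\,[\cI_c(P_F)]\in K_\E .
\end{equation}
Over $\K$, the stalks of these classes are, up to normalization, the generalized Green functions at $q=1$. They are computed by Lusztig's algorithm~\cite[\S24]{Lu2}.

Given any $w\in\Gamma_L$, with $\ell$-part $w_\ell$, let $L^\sharp\supset L$ be the centralizer in $G$ of the fixed space $\fz_L^{w_\ell}$. This Levi subgroup is normalized by $w$ and contains the representatives of $w_\ell$. So $w$ defines an $\ell$-regular element $w^\sharp\in\Gamma_{L^\sharp}$, and we write $(L,w)^\sharp=(L^\sharp,w^\sharp)$. For a Levi subgroup $M$ and an $\ell$-regular $\gamma\in\Gamma_M$, define
\[
C(M,\gamma)=\operatorname{span}\bigl\{Q_{c,w}\ \big|\ c=(L,\cO_L,\cE_L)\in\fM_{G,\K},\ (L,w)^\sharp\text{ is $G$-conjugate to }(M,\gamma)\bigr\}\subset K_\K .
\]

\begin{thm}\label{thm:main}
Let $M$ be a Levi subgroup of $G$ and let $\gamma\in\Gamma_M$ be $\ell$-regular. As $(\cO_M,\cE_M)$ runs over the cuspidal pairs for $M$ over $\bk$, the classes $Q_{(M,\cO_M,\cE_M),\gamma}$ form a basis of $d(C(M,\gamma))$.
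\end{thm}

Call $w\in\Gamma_L$ \emph{$\ell$-elliptic} if $\fz_L^{w_\ell}=\fz_G$. For $M=G$ the theorem says that the cuspidal simple objects over $\bk$ span the same subspace of $K_\bk$ as the classes $d(Q_{c,w})$ with $w$ $\ell$-elliptic.

\subsection{Classification of cuspidal pairs}

The classification reduces to simply connected quasi-simple groups~\cite[\S5.3]{AHJR2}. It was known in classical types~\cite{AHJR1,AHJR2}. In exceptional types it was known for good $\ell$, for $G_2$, and for $E_6$ with $\ell=3$~\cite{AHJR3}. Table~\ref{tab:cusp} covers the eight remaining cases. There $\chi$ denotes any nontrivial central character, and $\varepsilon$ the sign character of a symmetric group.

\begin{table}[ht]
\[
\begin{array}{|c|c|l|}
\hline
G&\ell&\text{cuspidal pairs}\\
\hline\hline
F_4&2&(\cO,\ubk)\text{ for each of the four distinguished orbits }\cO\\
&3&(F_4,\ubk),\ (F_4(a_1),\ubk),\ (F_4(a_3),\varepsilon)\\
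\hline
E_6&2&(E_6,\chi),\ (E_6(a_3),1\times\chi)\\
\hline
E_7&2&(\cO,\ubk)\text{ for each of the six distinguished orbits }\cO\\
&3&(E_7,\chi),\ (E_7(a_2),\chi),\ (E_7(a_5),\varepsilon\times\chi)\\
\hline
E_8&2&(\cO,\ubk)\text{ for each of the ten distinguished orbits }\cO\neq E_8(b_6)\\
&3&(E_8,\ubk),\ (E_8(a_1),\ubk),\ (E_8(a_2),\ubk),\ (E_8(a_3),\varepsilon),\\
&&(E_8(a_4),\varepsilon),\ (E_8(a_5),\varepsilon),\ (E_8(b_6),\varepsilon),\ (E_8(a_7),\varepsilon)\\
&5&(E_8,\ubk),\ (E_8(a_1),\ubk),\ (E_8(a_3),\varepsilon),\ (E_8(b_5),\varepsilon),\ (E_8(a_7),\varepsilon)\\
\hline
\end{array}
\]
\caption{Cuspidal pairs for simply connected groups in the remaining cases}\label{tab:cusp}
\end{table}

\begin{thm}\label{thm:cusp}
\leavevmode
\begin{enumerate}
\item Table~\ref{tab:cusp} lists exactly the cuspidal pairs in the cases shown.
\item For any $G$ and $\ell$, two cuspidal pairs with the same orbit and the same central character are equal.
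\item For any $G$ and $\ell$ and any cuspidal pair $(\cO,\cE)$, the Fourier--Sato transform of $\IC(\cO,\cE)$ is isomorphic to $\IC(\cO+\fz_G,\cE\boxtimes\ubk)$.
\end{enumerate}
\end{thm}

Part (2) is~\cite[Conjecture 6.9]{AHJR3}. That paper obtained the rows for $F_4$ and $E_7$ with $\ell=2$ conditionally on the conjecture. Part (3) answers the question raised in~\cite[Remark 2.13]{AHJR1}, and its proof uses no classification of modular cuspidal pairs.

\subsection{Determination of the correspondence}

\begin{thm}\label{thm:det}
For every $G$ and $\ell$, the induction series and the bijections $\Psi_c$ over $\bk$ are given by the rule of Theorem~\ref{thm:rule}. Apart from the list of cuspidal data, now complete, this rule uses only Lusztig's correspondence, the stalks of the classes $Q_{c,w}$ over $\K$, and the Brauer characters of the groups $A_G(x)$ and $\Gamma_L$. Moreover, a canonical bijection~\eqref{eqn:gsc}, with $\Psi_c$ parametrizing the induction series of $c$, exists over every field of characteristic $\ell$.
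\end{thm}

The rule is a Gaussian elimination. We carry it out in closed form for $\Sp(2n)$ with $\ell$ odd (\S\ref{ss:sp}). For exceptional groups at good primes, we reduce the bijections left open in~\cite[\S7.2]{AHJR3} to reading a character table (\S\ref{ss:good}). We do not tabulate the non-cuspidal series of the exceptional groups.

\subsection{Overview of the proofs and earlier work}

Section~\ref{sec:operators} constructs an action of $\Gamma_M$ on the functor ``restrict to $M$, then induce back''. Traces of $\ell$-regular elements give operators on $K_\K$ and $K_\bk$ that commute with $d$. In Section~\ref{sec:proof} both sides of Theorem~\ref{thm:main} are identified as joint eigenspaces of these operators. Sections~\ref{sec:cusp} and~\ref{sec:det} then use the fact that a set of simple objects can be recovered from its span by looking at orbits of maximal dimension.

To our knowledge, the whole correspondence had been determined only in type $A$, for symplectic and special orthogonal groups with $\ell=2$, for $G_2$, and when $\ell$ does not divide the order of the Weyl group~\cite{AHJR1,AHJR2,AHJR3}. The principal series was determined in~\cite{Ju,JLS}, and some further series in~\cite[\S\S5, 7]{AHJR3}. Later work treats the derived category in rather good characteristic~\cite{AHJR4}, character sheaves on Lie algebras~\cite{Sa}, and disconnected groups~\cite{PR}.

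Several ingredients are borrowed. Reading off a modular correspondence from triangularity with respect to nilpotent orbits is Juteau's idea~\cite{Ju}. Describing parabolic restriction by an \'etale map over a regular locus is a known technique in characteristic zero, and Lemma~\ref{lem:etale} is in the spirit of Gunningham~\cite[\S3]{Gu} and Li--Nadler~\cite[\S6.4]{LN}. The operator of \S\ref{ss:fourier} comes from the geometric Ringel duality of Achar--Mautner~\cite{AM}. Sorting conjugacy classes by their $\ell$-parts is modelled on Brauer's $\ell$-sections. Finally, Theorem~\ref{thm:cusp}(1) relies on the count of cuspidal pairs in~\cite[Table 1.1]{AHJR3}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Operators attached to Levi subgroups}\label{sec:operators}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Summands of induced sheaves}\label{ss:recall}

Let $\E\in\{\K,\bk\}$ and let $c=(L,\cO_L,\cE_L)$ be a cuspidal datum over $\E$. Write $\bT$ for the Fourier--Sato transform. We use the following results.

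\begin{enumerate}
\item[(A)] The orbit $\cO_L$ is distinguished~\cite[Proposition 2.6]{AHJR2}, and $N_G(L)$ fixes $(\cO_L,\cE_L)$~\cite[Proposition 3.1]{AHJR3}.
\item[(B)] We have $\bT\,\IC(\cO_L,\cE_L)\cong\IC(\cO'_L+\fz_L,\cE'_L\boxtimes\underline{\E})$ for a cuspidal pair $(\cO'_L,\cE'_L)$. Put $S_c=\cO'_L+\{z\in\fz_L\mid G_z=L\}$. The map
\[
\varpi:\widetilde Y_c=G\times^L S_c\to Y_c=G\cdot S_c
\]
is a Galois covering with group $\Gamma_L$. If $\widetilde\cE$ is the local system on $\widetilde Y_c$ defined by $\cE'_L$, then $\bT\,\Ind^G(c)\cong\IC(Y_c,\varpi_*\widetilde\cE)$. See~\cite[Corollaries 2.12 and 2.18]{AHJR1} and~\cite[\S2.1]{AHJR2}.
\item[(C)] Exactly one indecomposable summand of $\varpi_*\widetilde\cE$ has an $\IC$-extension that is nonzero on the orbit induced from $\cO'_L$. Its head $\overline\cE$ satisfies $\varpi^*\overline\cE\cong\widetilde\cE$~\cite[Theorem 3.1]{AHJR2}.
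\end{enumerate}

An $\E[\Gamma_L]$-module $V$ defines a local system $\cL_V$ on $Y_c$, and we put
\[
\cI_c(V)=\bT^{-1}\IC(Y_c,\overline\cE\otimes\cL_V).
\]
Since $\End(\widetilde\cE)=\E$, Galois descent shows that the additive functor $\cI_c$ is fully faithful. It sends $\E[\Gamma_L]$ to $\Ind^G(c)$. By the definition of~\eqref{eqn:gsc}, it sends a simple module $F$ to $\IC(\Psi_c(F))$. The summand in (C) corresponds to the projective cover of the trivial module.

Let $K_\E^{<c}$ be the span of the simple objects in the series $c'$ with $\dim Y_{c'}<\dim Y_c$. The composition factors of $\IC(Y_c,\overline\cE\otimes\cL_V)$ either come from those of $V$ or are supported on the boundary of $Y_c$. So for $P$ projective,
\[
[\cI_c(P)]\equiv\sum_F[P:F]\,[\cI_c(F)]\pmod{K_\E^{<c}}.
\]

Consider the $\K$-valued class functions on $\Gamma_L$, required to vanish on $\ell$-singular elements if $\E=\bk$. The $\varphi_F$ form a basis of this space, and so do the characters of the $P_F$. Let $\iota_c$ be the linear map to $K_\E$ that sends the character of each projective module $P$ to $[\cI_c(P)]$. Then
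\begin{equation}\label{eqn:triang}
\iota_c(\varphi_F)\equiv[\cI_c(F)]\pmod{K_\E^{<c}}.
\end{equation}
By the orthogonality relations, $Q_{c,w}=\iota_c(\delta_w)$, where $\delta_w$ equals $|Z_{\Gamma_L}(w)|$ on the class of $w$ and vanishes elsewhere. By~\eqref{eqn:gsc} and~\eqref{eqn:triang}, \emph{the $Q_{c,w}$ form a basis of $K_\E$}. Here $c$ runs over $\fM_{G,\E}$, and $w$ over the conjugacy classes of $\Gamma_L$ (the $\ell$-regular ones if $\E=\bk$).

\subsection{An action of the relative Weyl group}

Fix a Levi subgroup $M$ and a parabolic subgroup with Levi factor $M$ and unipotent radical $N$. Let $\Ind$ be the induction functor and $\Res$ its left adjoint. Both are exact over $\K$ and over $\bk$~\cite[\S2.1]{AHJR1}. Put $\Theta=\Ind\circ\Res$.

In this subsection we also allow $\E=\O$, and then consider only torsion-free perverse sheaves. These are the constructible complexes whose derived reduction to $\bk$ is perverse. The functors $\Ind$, $\Res$ and $\bT$ commute with extension of scalars~\cite[Remark 2.23]{AHJR1}, so they preserve this class.

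Let $y_s$ denote the semisimple part of $y\in\fg$, and set
\[
U=\{y\in\fg\mid G_{y_s}\subset M\}=\{y\in\fm\mid\det(\operatorname{ad}y,\fg/\fm)\neq0\}.
\]
The action map $\pi:G\times^MU\to\fg$ is \'etale. The group $\Gamma_M$ acts on its source by $\gamma\cdot[g,y]=[g\dot\gamma^{-1},\dot\gamma\cdot y]$, where a dot denotes a representative in $G$. The map $\pi$ is invariant under this action.

\begin{lem}\label{lem:etale}
For $\cF',\cF\in\Perv_G(\cN_G,\E)$ there is a natural isomorphism
\begin{equation}\label{eqn:hom}
\Hom(\cF',\Theta\cF)\cong\Hom(\pi^*\bT\cF',\pi^*\bT\cF),
\end{equation}
compatible with extension of scalars from $\O$ to $\K$ and $\bk$.
\end{lem}

\begin{proof}
First we show that
\begin{equation}\label{eqn:ff}
\cG\mapsto(\bT_\fm\cG)|_U\quad\text{is fully faithful on }\Perv_M(\cN_M,\E).
\end{equation}
As $\cG$ is supported in $[\fm,\fm]$, its transform $\bT_\fm\cG$ is a shift of the pullback of $\bT_{[\fm,\fm]}\cG$ under the projection $\fm\to[\fm,\fm]$. The restriction of this projection to $U$ is smooth. Each of its fibres is a nonempty Zariski open subset of $\fz_M$, hence connected. Pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves~\cite[\S3.6]{Ac}, which proves~\eqref{eqn:ff}.

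Next, Fourier transform commutes with parabolic restriction~\cite[Corollary 2.10]{AHJR1}. This follows from base change and the compatibility of $\bT$ with linear maps, so it also holds over $\O$. Thus $\bT_\fm\Res\cF$ is the $!$-pushforward to $\fm$ of $(\bT\cF)|_{\fm+\operatorname{Lie}N}$. The action map $N\times U\to U+\operatorname{Lie}N$ is an isomorphism, and $\bT\cF$ is $N$-equivariant. Hence
\begin{equation}\label{eqn:res}
(\bT_\fm\Res\cF)|_U\cong(\bT\cF)|_U[-\dim G/M],
\end{equation}
naturally in $\cF$. The right side corresponds to $\pi^*\bT\cF$ under the equivalence $\Perv_M(U,\E)\cong\Perv_G(G\times^MU,\E)$.

Now combine~\eqref{eqn:ff} and~\eqref{eqn:res} with the adjunction $\Hom(\cF',\Theta\cF)\cong\Hom(\Res\cF',\Res\cF)$. Each step commutes with extension of scalars.
\end{proof}

Since $\pi$ is invariant, $\Gamma_M$ acts on the right side of~\eqref{eqn:hom}, naturally in both variables. By Yoneda's lemma it acts on the functor $\Theta$, compatibly with extension of scalars.

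Let $\gamma\in\Gamma_M$ have order $e$ prime to $\ell$. The idempotents of $\O[\langle\gamma\rangle]$ split $\Theta$ into eigenfunctors $\Theta_\zeta$, indexed by the $e$-th roots of unity $\zeta\in\O$. Over $\K$ and $\bk$ these functors are exact, so we can define an endomorphism of $K_\E$ by
\[
T_{M,\gamma}[\cF]=\sum_\zeta\zeta\,[\Theta_\zeta\cF].
\]
If $\cF_\O$ is a torsion-free $\O$-form of $\cF$, then $\Theta_\zeta\cF_\O$ is a torsion-free $\O$-form of $\Theta_\zeta\cF$, with reduction $\Theta_\zeta(\bk\otimes^L_\O\cF_\O)$. Therefore
\begin{equation}\label{eqn:commute}
d\circ T_{M,\gamma}=T_{M,\gamma}\circ d.
\end{equation}

\subsection{Computation of the operators}

Return to $\E\in\{\K,\bk\}$ and $c=(L,\cO_L,\cE_L)$. The set
\[
X=\{gM\in G/M\mid g^{-1}Lg\subset M\}
\]
is finite, and $\Gamma_L\times\Gamma_M$ acts on it by $(w,\gamma)\cdot gM=\dot wg\dot\gamma^{-1}M$.

\begin{prop}\label{prop:theta}
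For a projective $\E[\Gamma_L]$-module $P$, there is a $\Gamma_M$-equivariant isomorphism
\[
\Theta\,\cI_c(P)\cong\cI_c(P\otimes\E[X]).
\]
\end{prop}

\begin{proof}
For $y\in S_c$ we have $G_{y_s}=L$, so
\begin{equation}\label{eqn:fibre}
g^{-1}\cdot y\in U\iff gM\in X.
\end{equation}
Thus $\varpi^{-1}(U)$ is the disjoint union, over $gM\in X$, of the open and closed pieces $Mg^{-1}\times^LS_c$. The piece indexed by $gM$ is the part lying over $U$ of the variety $\widetilde Y_{g^{-1}\cdot c}$ formed for the group $M$. Applying (B) to both $G$ and $M$, we get
\[
(\bT\,\Ind^G(c))|_U[-\dim G/M]\cong\bigoplus_{gM\in X}(\bT_\fm\Ind^M(g^{-1}\cdot c))|_U.
\]
By~\eqref{eqn:ff} and~\eqref{eqn:res}, it follows that $\Res\,\Ind^G(c)\cong\bigoplus_{gM\in X}\Ind^M(g^{-1}\cdot c)$. By transitivity of induction, $\Theta\,\Ind^G(c)$ is then a direct sum of copies of $\Ind^G(c)$. Since $\cI_c$ is fully faithful, we conclude that $\Theta\,\cI_c(P)\cong\cI_c(P')$ for some projective module $P'$ with a commuting action of $\Gamma_M$.

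It remains to identify $P'$. By~\eqref{eqn:fibre}, the map $([h,y],gM)\mapsto[hg,g^{-1}\cdot y]$ induces a $\Gamma_M$-equivariant isomorphism $(\widetilde Y_c\times X)/\Gamma_L\cong\pi^{-1}(Y_c)$ of varieties \'etale over $Y_c$. \'Etale pullback commutes with $\IC$-extension. So for any projective $V$, Lemma~\ref{lem:etale} and Galois descent give
\begin{align*}
\Hom_{\Gamma_L}(V,P')&\cong\Hom_{\pi^{-1}(Y_c)}\bigl(\pi^*(\overline\cE\otimes\cL_V),\pi^*(\overline\cE\otimes\cL_P)\bigr)\\
&\cong\Bigl(\bigoplus_{X}\End(\widetilde\cE)\otimes\Hom_\E(V,P)\Bigr)^{\Gamma_L}
=\Hom_{\Gamma_L}(V,P\otimes\E[X]).
\end{align*}
These isomorphisms are natural in $V$ and $\Gamma_M$-equivariant. Taking $V=\E[\Gamma_L]$ finishes the proof.
\end{proof}

The number of fixed points of $(w,\gamma)$ on $X$ is
\[
n(L,w;M,\gamma)=\#\{gM\mid g^{-1}Lg\subset M,\ g^{-1}\dot wg\in\dot\gamma M\}.
\]
The eigenspaces $\O[X]_\zeta$ of $\gamma$ are $\O$-forms of the $\K[X]_\zeta$, with reductions $\bk[X]_\zeta$. So over either field, $\sum_\zeta\zeta\,[\E[X]_\zeta]$ has character $w\mapsto n(L,w;M,\gamma)$. Proposition~\ref{prop:theta} says that $\iota_c$ intertwines multiplication by this function with $T_{M,\gamma}$. In other words,
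\begin{equation}\label{eqn:eigen}
T_{M,\gamma}\,Q_{c,w}=n(L,w;M,\gamma)\,Q_{c,w}.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completion of the proof of Theorem~\ref{thm:main}}\label{sec:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Joint eigenspaces}

Regard $n(L,w;-)$ as a function on the pairs $(M,\gamma)$ with $\gamma$ $\ell$-regular.

\begin{lem}\label{lem:marks}
We have $n(L,w;-)=n(L',w';-)$ if and only if $(L,w)^\sharp$ and $(L',w')^\sharp$ are $G$-conjugate.
\end{lem}

\begin{proof}
We first show that $n(L,w;M,\gamma)=n(L^\sharp,w^\sharp;M,\gamma)$. A coset counted on the right is counted on the left, since $L\subset L^\sharp$. Conversely, let $gM$ be counted on the left, and write $w_\ell=w^a$. The image of $g^{-1}\dot w^ag$ in $\Gamma_M$ has $\ell$-power order and is a power of $\gamma$, so it is trivial. Thus $gMg^{-1}$ contains both $L$ and $\dot w^a$. Hence $g\cdot\fz_M\subset\fz_L^{w_\ell}$, and taking centralizers gives $L^\sharp\subset gMg^{-1}$, as required.

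This proves the ``if'' direction, and reduces the converse to the case where $w$ and $w'$ are $\ell$-regular. In that case $n(L',w';L,w)=n(L,w;L,w)>0$. So some $g$ satisfies $g^{-1}L'g\subset L$ and $g^{-1}\dot w'g\in\dot wL$. By symmetry $\dim L=\dim L'$, and therefore $g^{-1}$ conjugates $(L',w')$ to $(L,w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eqn:eigen}, all the operators $T_{M',\gamma'}$ are diagonal in the bases $(Q_{c,w})$ of $K_\K$ and $K_\bk$. Consider the system of eigenvalues $n(M,\gamma;-)$. By Lemma~\ref{lem:marks}, its joint eigenspace in $K_\K$ is $C(M,\gamma)$. By the same lemma and (A), its joint eigenspace in $K_\bk$ has as a basis the classes in the statement.

The map $d$ is surjective. Indeed, $d[\IC(\cO,\cE)]$ is the class of the $\IC$-extension of the reduction of $\cE$, plus terms on smaller orbits, and the decomposition map of the finite group $A_G(x)$ is surjective. By~\eqref{eqn:commute}, $d$ respects the two decompositions into joint eigenspaces. Hence it maps each joint eigenspace onto the corresponding one.
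\end{proof}

\subsection{Fourier transform of cuspidal pairs}\label{ss:fourier}

Let $D$ be the endomorphism of $K_\E$ that sends $[\cF]$ to the class of the complex $(\bT\cF)|_{\cN_G}$. It commutes with $d$. For $w\in\Gamma_L$, write $\det(w)$ for its determinant on $\fz_L$. Since $w$ has finite order and preserves a real form of $\fz_L$, we have $\det(w)=(-1)^{\dim\fz_L-\dim\fz_L^w}$.

\begin{prop}\label{prop:D}
Over both $\K$ and $\bk$ we have $D\,Q_{c,w}=(-1)^{\dim\fz_L^w}Q_{c,w}$.
\end{prop}

\begin{proof}
Over $\K$, the group $\Gamma_L$ is a Weyl group acting on $\fz_L$ by reflections. Lusztig's correspondence, defined by restricting to $\cN_G$, differs from $\Psi_c$ by the sign character (\cite[\S3.7 and Theorem 3.8(c)]{EM}; see~\cite[\S5.2]{AHJR3}). That is,
\[
(\bT\,\cI_c(F))|_{\cN_G}\cong\cI_c(F\otimes\det)[\dim\fz_L].
\]
This gives the formula over $\K$.

We have $\fz_{L^\sharp}=\fz_L^{w_\ell}$, and hence $\fz_{L^\sharp}^{w^\sharp}=\fz_L^w$. So $D$ acts on $C(M,\gamma)$ by the scalar $(-1)^{\dim\fz_M^\gamma}$. The formula over $\bk$ now follows from Theorem~\ref{thm:main}.
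\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}(3)]
For $c=(G,\cO,\cE)$ we have $Q_{c,1}=[\IC(\cO,\cE)]$. By (B), $D\,Q_{c,1}=(-1)^{\dim\fz_G}[\IC(\cO',\cE')]$. Proposition~\ref{prop:D} forces $(\cO',\cE')=(\cO,\cE)$.
\end{proof}

From now on we may drop the primes in (B) and (C).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cuspidal pairs in bad characteristic}\label{sec:cusp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Leading pairs}

For $x\in K_\E$ and a nilpotent orbit $\cO$, let $x|_\cO$ be the alternating sum of the cohomology sheaves of $x$ on $\cO$. This is a linear combination of irreducible local systems; write $\rk_\cO(x)$ for its rank. The operation $x\mapsto x|_\cO$ commutes with modular reduction.

Say that $(\cO,\cE)$ is a \emph{leading pair} of $x$ if $\cE$ occurs in $x|_\cO$, and $x$ vanishes on all orbits of dimension greater than $\dim\cO$. Equivalently, when $x$ is expanded in simple objects, $\IC(\cO,\cE)$ occurs and no term has a support of greater dimension. For a subspace $V\subset K_\E$, let $\Lead(V)$ be the set of leading pairs of its elements. The second description shows that
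\begin{equation}\label{eqn:lead}
\Lead\bigl(\operatorname{span}\{[\IC(p)]\mid p\in\Sigma\}\bigr)=\Sigma\qquad\text{for every }\Sigma\subset\fN_{G,\E}.
\end{equation}
By Theorem~\ref{thm:main}, \emph{the set of cuspidal pairs over $\bk$ is $\Lead(d(C(G,1)))$}.

\subsection{A test for cuspidality}

Let $G$ be semisimple and let $c=(L,\cO_L,\cE_L)\in\fM_{G,\K}$. An element of $\Gamma_L$ is $\ell$-elliptic exactly when all its eigenvalues on $\fz_L$ have order divisible by $\ell$. The sign character is constant on such elements. So it does no harm, in this section and the appendix, to attach characters of $\Gamma_L$ to pairs by Lusztig's convention, in which the trivial character goes with the largest orbit of the series.

For a formal linear combination $\lambda=\sum a_w\,w$ of elements of $\Gamma_L$ and a character $\phi$, put $\phi(\lambda)=\sum a_w\phi(w)$.

\begin{prop}\label{prop:test}
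Let $\phi_0\in\Irr(\K[\Gamma_L])$ be attached to $(\cO,\cE)$, with $\cE$ of rank one. Let $\lambda$ be a linear combination of $\ell$-elliptic elements. Assume that:
\begin{enumerate}
\item $\phi_0(\lambda)\neq0$;
\item $\phi(\lambda)=0$ for every other $\phi$ attached to $\cO$ or to a distinguished orbit of greater dimension;
\item each non-distinguished orbit of dimension greater than $\dim\cO$ either carries at most one pair in the series of $c$, or has $|A_G(x)|$ prime to $\ell$.
\end{enumerate}
Then the modular reduction of $(\cO,\cE)$ is cuspidal.
\end{prop}

\begin{proof}
The class $x=\sum a_wQ_{c,w}$ lies in $C(G,1)$. Up to a global sign, the coefficient in $x$ of the simple object attached to $\phi$ is $\phi(\lambda)$. Let $\cO_1$ be an orbit of maximal dimension with $x|_{\cO_1}\ne0$.

Suppose that $\dim\cO_1>\dim\cO$. By (2), $\cO_1$ is not distinguished. By (3), the reduction of $x|_{\cO_1}$ is nonzero. So $d(x)$ has a leading pair on $\cO_1$. That pair is cuspidal, contradicting (A).

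Hence $x$ vanishes on all orbits of dimension greater than $\dim\cO$. By (1) and (2), $x|_\cO$ is a nonzero multiple of $[\cE]$. So the reduction of $(\cO,\cE)$ is a leading pair of $d(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cusp}(1) and (2)}

In each case, the number of pairs in Table~\ref{tab:cusp} equals the number of cuspidal pairs found in~\cite[Table 1.1]{AHJR3}. These numbers are $4,3$ for $F_4$; $2$ for each nontrivial $\chi$ for $E_6$; $6,3$ for $E_7$; and $10,8,5$ for $E_8$. So for part (1) it suffices to show that each listed pair is cuspidal.

The pairs on $F_4(a_3)$, $E_6(a_3)$, $E_7(a_5)$ and $E_8(a_7)$ are reductions of cuspidal pairs over $\K$, hence cuspidal~\cite[\S6.4]{AHJR3}. For the others we apply Proposition~\ref{prop:test}. In types $F_4$ and $E_8$ we use the principal series. In types $E_6$ and $E_7$ we use the non-cuspidal series with a nontrivial central character over $\K$, for which $\Gamma_L$ is $W(G_2)$ and $W(F_4)$ respectively. The appendix defines elements $v_i\in W(F_4)$ and $w_i\in W(E_8)$, and lists the relevant characters with their orbits and values.

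For the regular orbit, $\phi_0$ is trivial, and $\lambda$ can be any single $\ell$-elliptic element. A Coxeter element serves in every case. Its characteristic polynomial is $\Phi_6$, $\Phi_{12}$ or $\Phi_{30}$, for $W(G_2)$, $W(F_4)$ or $W(E_8)$ respectively.

For the remaining orbits we use Table~\ref{tab:tests}. In it, $w^\pm$ stands for the formal combination $\frac12(w\pm w_0w)$, where $w_0=-1\in W(E_8)$. The element $w_0$ acts on $\phi_{n,b}$ by $(-1)^b$. So $\phi_{n,b}(w^+)$ equals $\phi_{n,b}(w)$ for $b$ even and $0$ for $b$ odd, and the reverse holds for $w^-$.

\begin{table}[ht]
\[
\begin{array}{|l|c|l|l|r|}
\hline
\cO&\ell&\lambda&\phi_0&\phi_0(\lambda)\\
\hline\hline
F_4(a_1)&2,3&v_3-v_6&\phi_{4,1}&2\\
F_4(a_2)&2&v_1+2v_3-v_4-2v_6&\phi_{9,2}&12\\
\hline
E_7(a_1)&2&v_4-v_6&\phi_{2,4}&3\\
E_7(a_2)&2,3&v_3-v_6&\phi_{4,1}&2\\
E_7(a_3)&2&v_1+2v_3-v_4-2v_6&\phi_{8,3}&-12\\
E_7(a_4)&2&v_1-6v_2-4v_3-v_4+6v_5+4v_6&\phi_{4,7}&-24\\
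\hline
E_8(a_1)&2,3&w_7-w_3&\phi_{8,1}&1\\
&5&w_8-w_3&\phi_{8,1}&1\\
E_8(a_2)&2,3&w_6-w_7&\phi_{35,2}&2\\
E_8(a_3)&2,5&2w_3+w_5-3w_8&\phi_{28,8}&6\\
&3&w_4^+-w_7&\phi_{28,8}&1\\
E_8(a_4)&2&w_7-w_9&\phi_{210,4}&3\\
&3&w_3^-+w_4^-&\phi_{160,7}&-1\\
E_8(b_4)&2&-5w_7+3w_8-w_9+3w_{10}&\phi_{50,8}&6\\
E_8(a_5)&2&3w_2+2w_3+6w_4-5w_5+6w_6+3w_7-15w_8&\phi_{300,8}&18\\
&3&w_2^+-4w_3^++w_6+2w_7&\phi_{300,8}&4\\
E_8(b_5)&2&3w_1-30w_2-8w_3+20w_5-15w_6-30w_7+60w_8&\phi_{56,19}&120\\
&5&2w_3^-+w_5^-&\phi_{56,19}&6\\
E_8(a_6)&2&-w_6-2w_7+3w_8-w_9+w_{10}&\phi_{1400,8}&3\\
E_8(b_6)&3&w_1^--10w_2^--16w_3^-&\phi_{840,13}&80\\
\hline
\end{array}
\]
\caption{Data for Proposition~\ref{prop:test}}\label{tab:tests}
\end{table}

The characteristic polynomials show that every element used is $\ell$-elliptic. Conditions (1) and (2) of Proposition~\ref{prop:test} follow by substituting the values in Tables~\ref{tab:F4} and~\ref{tab:E8}. In the last row, $\lambda$ kills every $\phi_{n,b}$ with $b$ even. This includes the two other characters $\phi_{2240,10}$ and $\phi_{175,12}$ attached to $E_8(b_6)$.

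We check condition (3) from~\cite[\S8.4]{CM}.
\begin{itemize}
\item In type $F_4$, the orbits of dimension greater than that of $F_4(a_2)$ are distinguished.
\item In type $E_7$, the only non-distinguished orbit in our series of dimension greater than that of $E_7(a_4)$ is $D_6$. It carries one pair of the series~\cite[Table 5.2]{AHJR3}.
\item In type $E_8$, the non-distinguished orbits of dimension greater than $224=\dim E_8(a_6)$ are $E_7$, $E_7(a_1)$ and $D_7$. They have trivial $A_G(x)$. For $E_8(b_6)$, of dimension $220$, we must add $E_7(a_2)$, $E_6+A_1$ and $D_7(a_1)$. These have $|A_G(x)|\le2$, and in this row $\ell=3$.
\end{itemize}

For $\ell$ odd, the reductions of the pairs attached to the $\phi_0$ are those of Table~\ref{tab:cusp}. For $\ell=2$ in types $F_4$, $E_7$ and $E_8$, every equivariant rank-one local system reduces to the constant one. This proves part (1).

By~\cite[\S5.3]{AHJR2}, part (2) reduces to simply connected quasi-simple groups. It holds in classical types by~\cite{AHJR2}, for good $\ell$ by~\cite[Theorem 1.5]{AHJR3}, and in types $G_2$ and $E_6$ by~\cite[\S6.4]{AHJR3}. In all other cases it can be read from Table~\ref{tab:cusp}.\qed

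%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Determining the correspondence}\label{sec:det}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The general rule}

Theorem~\ref{thm:main} gives the span of the $Q_{c,\gamma}$ for fixed $(M,\gamma)$. The next two lemmas let us normalize these classes and tell them apart. For $c=(M,\cO_M,\cE_M)$, let $\cO_c$ be the $G$-orbit induced from $\cO_M$. Note that $\dim Y_c=\dim\cO_c+\dim\fz_M$. We view the central character of $\cE_M$ as a character of $Z(G)/Z(G)^\circ$, which surjects onto $Z(M)/Z(M)^\circ$.

\begin{lem}\label{lem:rank}
Over $\K$ or $\bk$, the class $Q_{c,\gamma}$ has the same central character as $c$ and is supported on $\overline{\cO_c}$. There is an integer $r_c>0$, independent of $\gamma$, such that $\rk_{\cO_c}(Q_{c,\gamma})=r_c\det(\gamma)$.
\end{lem}

\begin{proof}
The first two assertions hold for $\Ind^G(c)$, by~\cite[Lemma 5.1]{AHJR2} and~\cite[Corollary 2.15]{AHJR1}. Hence they hold for its summands. The proof of that corollary also shows that $\Ind^G(c)|_{\cO_c}$ is a nonzero local system, placed in the even degree $-\dim\cO_c$. Let $r_c$ be its rank.

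Fourier transform commutes with induction. By base change and Theorem~\ref{thm:cusp}(3), we get $(\bT\,\Ind^G(c))|_{\cN_G}\cong\Ind^G(c)[\dim\fz_M]$. By (C), $\rk_{\cO_c}(D[\cI_c(P_F)])$ is therefore $(-1)^{\dim\fz_M}r_c$ if $F$ is trivial, and $0$ otherwise. So $\rk_{\cO_c}(D\,Q_{c,\gamma})=(-1)^{\dim\fz_M}r_c$ by~\eqref{eqn:Q}. Now apply Proposition~\ref{prop:D}.
\end{proof}

\begin{lem}\label{lem:inj}
A cuspidal datum $c$ over $\bk$ with Levi subgroup $M$ is determined by $\cO_c$ and its central character.
\end{lem}

\begin{proof}
By (A) and Theorem~\ref{thm:cusp}(2), it suffices to show that induction is injective on the distinguished orbits of $M$. We may assume that $G$ is quasi-simple and $M\ne G$. If $M$ has only factors of type $A$, it has a single distinguished orbit. If $G$ is exceptional, the distinguished orbits of $M$ have distinct dimensions~\cite[proof of Lemma 2.9]{AHJR2}, and induction preserves codimension.

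Otherwise, up to isogeny, $M=\prod_i\GL(n_i)\times G'$ with $G'$ symplectic or orthogonal. A distinguished orbit is regular in each $\GL(n_i)$. In $G'$ it is given by a partition into distinct even parts or distinct odd parts, respectively. Induction adds $2\sum n_i$ to the largest part~\cite[\S7.3]{CM}, and this operation is injective.
\end{proof}

\begin{thm}\label{thm:rule}
For each $c=(M,\cO_M,\cE_M)\in\fM_{G,\bk}$ and each $\ell$-regular $\gamma\in\Gamma_M$, there is an element $y_{c,\gamma}\in d(C(M,\gamma))$ that has the central character of $c$, is supported on $\overline{\cO_c}$, and has rank $\det(\gamma)$ on $\cO_c$. Choose such elements arbitrarily, and for $F\in\Irr(\bk[\Gamma_M])$ put
\[
y_{c,F}=\frac1{|\Gamma_M|}\sum_{\gamma\ \ell\text{-regular}}\varphi_F(\gamma)\,y_{c,\gamma},
\qquad
V_c=\operatorname{span}\{y_{c',F'}\mid\dim Y_{c'}<\dim Y_c\}.
\]
Then $\Psi_c(F)$ is the unique element of $\Lead(V_c+\K\,y_{c,F})\smallsetminus\Lead(V_c)$.
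\end{thm}

\begin{proof}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:rank}, one possible choice is $r_c^{-1}Q_{c,\gamma}$. Any choice has the form $y_{c,\gamma}=\sum a_{c'}Q_{c',\gamma}$, where $c'$ runs over the data with Levi subgroup $M$ and the central character of $c$. By Lemma~\ref{lem:inj}, the orbits $\cO_{c'}$ are distinct.

Take any $c'$ for which $\dim\cO_{c'}$ is maximal subject to $a_{c'}\ne0$. Then $y_{c,\gamma}$ has nonzero rank on $\cO_{c'}$, so $\cO_{c'}\subset\overline{\cO_c}$. It follows that $a_{c'}=0$ unless $c'=c$ or $\dim\cO_{c'}<\dim\cO_c$. Comparing ranks on $\cO_c$ gives $a_c=r_c^{-1}$. Thus $y_{c,\gamma}\equiv r_c^{-1}Q_{c,\gamma}$ modulo $K_\bk^{<c}$.

Since $|\Gamma_M|^{-1}\sum_\gamma\varphi_F(\gamma)\delta_\gamma=\varphi_F$, we deduce from~\eqref{eqn:triang} that
\[
y_{c,F}\equiv r_c^{-1}[\IC(\Psi_c(F))]\pmod{K_\bk^{<c}}.
\]
By induction on $\dim Y_c$, this gives $V_c=K_\bk^{<c}$. Hence $V_c+\K\,y_{c,F}$ is spanned by $K_\bk^{<c}$ and $[\IC(\Psi_c(F))]$. The claim follows from~\eqref{eqn:lead}.
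\end{proof}

The theorem refers to a class $d(x)$ only through its restrictions to orbits, which are the reductions of the virtual local systems $x|_\cO$. So the rule needs no modular intersection cohomology. Its inputs are those listed in Theorem~\ref{thm:det}. Lusztig's correspondence itself is known by~\cite{Lu1,LS,Spa,Lu3}.

\subsection{Exceptional groups at good primes}\label{ss:good}

Let $G$ be exceptional, with maximal torus $T$ and Weyl group $W$, and let $\ell$ be a good prime dividing $|W|$. The one bijection left undetermined in~\cite[\S7.2]{AHJR3} is $\Psi_c$ for $c=(M,[\ell],\ubk)$, with $M$ of type $A_{\ell-1}$.

By~\cite[proof of Lemma 4.8]{AHJR3}, the normalizer in $W$ of the Weyl group $\fS_\ell$ of $M$ is a direct product $\fS_\ell\times\Gamma_M$, and $\ell\nmid|\Gamma_M|$. Let $\sigma\in\fS_\ell$ be an $\ell$-cycle, and let $c_0$ be the principal cuspidal datum over $\K$. Then $(T,\sigma\gamma)^\sharp=(M,\gamma)$. Also $\det(\sigma\gamma)=\det(\gamma)$, because the fixed spaces agree and $\ell-1$ is even. Moreover $c$ is the only datum on $M$ with trivial central character.

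By Theorem~\ref{thm:main} and Lemma~\ref{lem:rank}, $d(Q_{c_0,\sigma\gamma})$ is a nonzero multiple of $Q_{c,\gamma}$, with a factor independent of $\gamma$. As every $F$ is projective, $[\IC(\Psi_c(F))]$ is a multiple of
\[
\sum_{E\in\Irr(\K[W])}\Bigl(\sum_{\gamma\in\Gamma_M}\varphi_F(\gamma)\varphi_E(\sigma\gamma)\Bigr)\,d[\IC(\Psi_{c_0}(E))].
\]
Here $\ell$ divides no $|A_G(x)|$. So $\Psi_c(F)$ is the reduction of $\Psi_{c_0}(E)$, where $E$ has the largest orbit among the representations with nonzero inner sum.

\subsection{The symplectic group in odd characteristic}\label{ss:sp}

Let $G=\Sp(2n)$ and let $\ell$ be odd. The cuspidal data $c_0$ over $\K$ correspond to the Levi subgroups $L=\GL(1)^m\times\Sp(j(j+1))$, with $\Gamma_L=W(B_m)$. By~\cite[Theorem 3.1]{AHJR1} and~\cite[Theorem 7.2]{AHJR2}, the data $c$ over $\bk$ correspond to the Levi subgroups
\[
M=\prod_{i\ge0}\GL(\ell^i)^{m_i}\times\Sp(j(j+1)),\qquad\text{with }\sum_im_i\ell^i=m\ \text{ and }\ \Gamma_M=\prod_iW(B_{m_i}).
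\]
Let $S^{\alpha,\beta}$ be the ordinary irreducible representation of a group $W(B_r)$ labelled by a bipartition $(\alpha,\beta)$. When $\alpha$ and $\beta$ are $\ell$-regular, let $D^{\alpha,\beta}$ be the corresponding simple module over $\bk$.

\begin{thm}
Let $c$ and $c_0$ be as above, with the same $j$, and let $F=\boxtimes_iD^{\alpha^i,\beta^i}\in\Irr(\bk[\Gamma_M])$. Let $\alpha$ be the partition formed by $\ell^i$ copies of each part of $\alpha^i$, for all $i$, and define $\beta$ likewise. Then $\Psi_c(F)$ is the modular reduction of $\Psi_{c_0}(S^{\alpha,\beta})$.
\end{thm}

The case where $M$ is a maximal torus is due to Juteau, Lecouvey and Sorlin~\cite{JLS}.

\begin{proof}
For $\gamma=(\gamma_i)\in\Gamma_M$, multiply the cycle lengths of each $\gamma_i$ by $\ell^i$, keeping the signs of the cycles. Let $\hat\gamma\in W(B_m)$ have the resulting signed cycle type. Then $\det(\hat\gamma)=\det(\gamma)$. Also $\cO_c=\cO_{c_0}$, by transitivity of induction.

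If $\gamma$ is $\ell$-regular, then $(L,\hat\gamma)^\sharp$ is conjugate to $(M,\gamma)$. Theorem~\ref{thm:main} and Lemma~\ref{lem:rank} give $d(Q_{c_0,\hat\gamma})=\kappa\,Q_{c,\gamma}$, with $\kappa=r_{c_0}/r_c$. If $\gamma$ is $\ell$-singular, then $L^\sharp$ has the same symplectic factor as $M$ and a smaller centre, so $d(Q_{c_0,\hat\gamma})\in K_\bk^{<c}$. Put
\[
S=\boxtimes_iS^{\alpha^i,\beta^i},\qquad z_{c,F}=\frac1{|\Gamma_M|}\sum_{\gamma\in\Gamma_M}\varphi_S(\gamma)\,Q_{c_0,\hat\gamma}.
\]
By~\eqref{eqn:triang}, with $[S:F']$ denoting a decomposition number,
\begin{equation}\label{eqn:sp}
d(z_{c,F})\equiv\kappa\sum_{F'}[S:F']\,[\IC(\Psi_c(F'))]\pmod{K_\bk^{<c}}.
\end{equation}

The Frobenius characteristic of the class function $\iota_{c_0}^{-1}(z_{c,F})$ is
\[
\prod_i(p_{\ell^i}\circ s_{\alpha^i})(x)\,(p_{\ell^i}\circ s_{\beta^i})(y).
\]
This equals $s_\alpha(x)s_\beta(y)$ plus a combination of other terms $s_{\alpha'}(x)s_{\beta'}(y)$ with $\alpha'\trianglerighteq\alpha$ and $\beta'\trianglerighteq\beta$. To see this, apply the involution $s_\mu\mapsto s_{\mu^t}$, which commutes with plethysm by odd power sums. Then compare highest monomials, using $\alpha^t=\sum_i\ell^i(\alpha^i)^t$.

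The symbol of $\Psi_{c_0}(S^{\alpha,\beta})$ is obtained by adding the parts of $\alpha^t$ and $\beta^t$ to two fixed increasing sequences. Up to a constant, the codimension of its orbit is $2\sum\min(a,b)$, summed over unordered pairs of entries of the symbol (see~\cite[\S12]{Lu1} and~\cite[\S4]{LS}). Lowering $\alpha^t$ or $\beta^t$ in the dominance order strictly increases this sum. So the other terms lie on orbits of smaller dimension, and the reduction $p_{c,F}$ of $\Psi_{c_0}(S^{\alpha,\beta})$ is a leading pair of $d(z_{c,F})$.

The pairs $p_{c,F}$ are all distinct, because the $\alpha^i$ and $\beta^i$ record the base-$\ell$ digits of the multiplicities of the parts of $\alpha$ and $\beta$. The decomposition numbers in~\eqref{eqn:sp} form a unitriangular matrix. So the $(c,F)$ can be ordered in such a way that, on each initial segment, the $d(z_{c,F})$ and the $[\IC(\Psi_c(F))]$ span the same space. By~\eqref{eqn:lead} and induction along this order, $p_{c,F}=\Psi_c(F)$.
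\end{proof}

\subsection{Arbitrary coefficient fields}

We finish the proof of Theorem~\ref{thm:det}. First note that $\Gamma_L$ has rational-valued characters whenever $L$ supports a cuspidal pair. It is enough to check this for $G$ quasi-simple. In exceptional types it follows from~\cite[Remark 6.5]{AHJR3}. In classical types, $\Gamma_L$ is a product of symmetric groups, or lies between $\prod W(D_{m_i})$ and $\prod W(B_{m_i})$. Every $w\in W(B_m)$ is conjugate under $W(D_m)$ to each generator of $\langle w\rangle$. For $w\in W(D_m)$ this is the rationality of $W(D_m)$. Otherwise, take a conjugating element in $W(B_m)$ and multiply it by $w$ if necessary. This proves the claim. Schur indices of finite groups are trivial in positive characteristic, so every field of characteristic $\ell$ splits $\Gamma_L$.

Now let $k$ be any field of characteristic $\ell$. Adjoining roots of unity gives a finite Galois extension $k'$ that is big enough; let $H$ be its Galois group. A simple $k[A_L(x)]$-module extends to the multiplicity-free sum of an $H$-orbit of simple modules. So $\fN_{L,k}=\fN_{L,k'}/H$ for every Levi subgroup $L$.

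Induction, restriction and $\Hom$ commute with field extension. Hence $\fM_{G,k}$ is identified with $\fM_{G,k'}/H$, and the series attached to the orbit of $c$ is the image of the series of $c$. The construction in \S\ref{ss:recall} is compatible with automorphisms of the coefficient field, so~\eqref{eqn:gsc} over $k'$ is $H$-equivariant. Finally, $H$ acts trivially on $\Irr(k'[\Gamma_L])=\Irr(k[\Gamma_L])$. Taking the quotient of~\eqref{eqn:gsc} by $H$ gives the bijection over $k$. It is independent of $k'$ by~\cite[Lemma 3.3]{AHJR3}.\qed

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tables of character values}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Characters are named as in~\cite{Ca2}. Each element is specified by its characteristic polynomial, written in terms of the cyclotomic polynomials $\Phi_i$. In the cases shown, this determines its conjugacy class~\cite{Ca1}.

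\subsection{The group $W(F_4)$}

The classes in Table~\ref{tab:F4} are stable under the graph automorphism. So the characters $\phi'_{n,b}$ and $\phi''_{n,b}$ that we need agree on them, and we omit the primes. The orbits for $F_4$ are from~\cite[\S13.3]{Ca2}; there $\phi_{4,1}$ and $\phi_{9,2}$ go with the constant local systems. The orbits for $E_7$ are from~\cite[Table 5.2]{AHJR3}, after tensoring with the sign character.

To check the values, note that $\phi_{4,1}$ is the reflection character, and that $\phi_{2,4}$ and $\phi_{1,12}$ are inflated from a quotient $\fS_3$. The rest follow from $\phi_{8,3}=\phi_{4,1}\phi_{2,4}$, $\phi_{4,7}=\phi_{4,1}\phi_{1,12}$ and $\phi_{9,2}=S^2\phi_{4,1}-1$.

\begin{table}[ht]
\[
\begin{array}{|l|l|l|rrrrrr|}
\hline
&&&v_1&v_2&v_3&v_4&v_5&v_6\\
\text{orbits for }F_4&\text{orbits for }E_7&&\Phi_2^4&\Phi_2^2\Phi_4&\Phi_6^2&\Phi_4^2&\Phi_8&\Phi_{12}\\
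\hline\hline
F_4&E_7&\phi_{1,0}&1&1&1&1&1&1\\
F_4(a_1),F_4(a_2)&E_7(a_1)&\phi_{2,4}&2&0&-1&2&0&-1\\
F_4(a_1)&E_7(a_2)&\phi_{4,1}&-4&-2&2&0&0&0\\
&E_7(a_3)&\phi_{1,12}&1&-1&1&1&-1&1\\
&E_7(a_3),E_7(a_4)&\phi_{8,3}&-8&0&-2&0&0&0\\
F_4(a_2)&D_6&\phi_{9,2}&9&1&0&-3&-1&0\\
&E_7(a_4)&\phi_{4,7}&-4&2&2&0&0&0\\
\hline
\end{array}
\]
\caption{Characters of $W(F_4)$; smaller orbits are not shown}\label{tab:F4}
\end{table}

\subsection{The group $W(E_8)$}

The orbits and local systems in Table~\ref{tab:E8} are from~\cite[\S13.3]{Ca2}, with $\rho$ the two-dimensional irreducible representation of $\fS_3$.

\begin{table}[ht]
\[
\setlength{\arraycolsep}{3.5pt}
\begin{array}{|lc|l|rrrrr|rrrrr|}
\hline
&&&w_1&w_2&w_3&w_4&w_5&w_6&w_7&w_8&w_9&w_{10}\\
\cO&\cE&&\Phi_6^4&\Phi_6^2\Phi_{12}&\Phi_{30}&\Phi_6\Phi_{18}&\Phi_{10}^2&\Phi_{12}^2&\Phi_{24}&\Phi_{20}&\Phi_8^2&\Phi_4^2\Phi_{12}\\
\hline\hline
E_8&1&\phi_{1,0}&1&1&1&1&1&1&1&1&1&1\\
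\hline
E_8(a_1)&1&\phi_{8,1}&4&2&-1&1&2&0&0&0&0&0\\
\hline
E_8(a_2)&1&\phi_{35,2}&5&1&0&-1&0&1&-1&0&-1&-2\\
\hline
E_8(a_3)&1&\phi_{112,3}&-4&-2&1&-1&-2&0&0&0&0&0\\
&\varepsilon&\phi_{28,8}&10&2&0&1&3&-2&0&-1&0&1\\
\hline
E_8(a_4)&1&\phi_{210,4}&-15&-3&0&0&0&1&1&0&-2&1\\
&\varepsilon&\phi_{160,7}&20&2&0&-1&0&0&0&0&0&0\\
\hline
E_8(b_4)&1&\phi_{560,5}&-20&-2&0&1&0&0&0&0&0&0\\
&\varepsilon&\phi_{50,8}&5&1&0&-1&0&1&-1&0&2&1\\
\hline
E_8(a_5)&1&\phi_{700,6}&10&2&0&1&0&-2&0&0&0&-2\\
&\varepsilon&\phi_{300,8}&30&2&0&0&0&2&0&0&0&2\\
\hline
E_8(b_5)&1&\phi_{1400,7}&40&4&0&1&0&0&0&0&0&0\\
&\rho&\phi_{1008,9}&-36&-2&-1&0&2&0&0&0&0&0\\
&\varepsilon&\phi_{56,19}&16&0&1&1&4&0&0&0&0&0\\
\hline
E_8(a_6)&1&\phi_{1400,8}&50&2&0&-1&0&-2&0&0&0&1\\
&\rho&\phi_{1575,10}&-45&-1&0&0&0&3&-1&0&-1&0\\
&\varepsilon&\phi_{350,14}&35&-1&0&-1&0&-1&1&0&-2&-1\\
\hline
E_8(b_6)&\varepsilon&\phi_{840,13}&60&-2&0&0&0&0&0&0&0&0\\
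\hline
\end{array}
\]
\caption{Characters of $W(E_8)$}\label{tab:E8}
\end{table}

The entries belong to the known character table of $W(E_8)$~\cite{Fr}. We computed them from the following formulas, which also allow a check by hand. Define $h_i$ and $e_i$ by $\det(1-tw)^{-1}=\sum h_it^i$ and $\det(1+tw)=\sum e_it^i$. On the ten classes shown we have $h_3=0$ and
\begin{align*}
\phi_{8,1}&=-\phi_{112,3}=h_1, & \phi_{35,2}&=h_2-1, & \phi_{28,8}&=e_2,\\
\phi_{210,4}&=h_4, & \phi_{160,7}&=h_1(h_2-1), & \phi_{560,5}&=h_5+h_1,\\
\phi_{50,8}&=\det(1-w)+h_2-2, & \phi_{700,6}&=h_6+h_1^2, & \phi_{300,8}&=h_2^2-h_2,\\
\phi_{1400,7}&=h_1(1-h_2-h_4), & \phi_{1008,9}&=h_1(h_4-h_2)-2h_5, & \phi_{56,19}&=e_3,\\
\phi_{1400,8}&=e_2\,\phi_{50,8}, & \phi_{1575,10}&=h_1^2-h_2e_2-1, & \phi_{350,14}&=e_1e_3-e_2-e_4,
\end{align*}
together with $\phi_{840,13}=e_2e_3-e_1e_4-e_1e_2+e_3$.

These formulas come from three kinds of identities in the character ring.
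\begin{itemize}
\item The characters of $\mathrm{O}(8)$ labelled $[1]$, $[2]$, $[3]$, $[1^2]$, $[1^3]$, $[21]$, $[22]$, $[31]$, $[211]$, $[32]$, $[221]$ remain irreducible on $W(E_8)$, with $[31]=\phi_{567,6}$. In addition,
\begin{gather*}
[4]=\phi_{210,4}+\phi_{84,4},\qquad [5]=\phi_{560,5}+\phi_{112,3},\qquad [41]=\phi_{1008,9}+\phi_{560,5},\\
[6]=\phi_{700,6}+\phi_{567,6}+\phi_{84,4}+\phi_{35,2}.
\end{gather*}
\item The two nonzero orbits on the root lattice modulo $2$ have permutation characters $1+\phi_{35,2}+\phi_{84,4}$ and $1+\phi_{50,8}+\phi_{84,4}$. On our classes these take the values $0$ and $\det(1-w)-1$.
\item We have $\phi_{28,8}\phi_{50,8}=\phi_{1400,8}$ and $\phi_{28,8}\phi_{84,4}=\phi_{1575,10}+\phi_{567,6}+\phi_{210,4}$.
\end{itemize}

\end{document}
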